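\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathbf e}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Equilibrium measure in higher codimension]{Equilibrium measure, harmonic measure, and absolute continuity on Lipschitz graphs of higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorems of F.~and M.~Riesz and of Dahlberg, the classical equilibrium measure of a rectifiable plane arc, or of a Lipschitz hypersurface, is absolutely continuous. We show that both theorems fail in higher codimension. There are a rectifiable Jordan arc in $\R^3$ and a Lipschitz graph in $\R^4$ whose logarithmic equilibrium measures have supports of dimension less than $1$. For every $d\ge2$, there is an analogous $d$-dimensional Lipschitz graph for the kernel $|x-y|^{1-d}$. On the other hand, for the kernel $|x-y|^{-s}$ with $d-1\le s<d$ (logarithmic if $s=0$), the equilibrium measure has an $L^p$ density on $d$-dimensional graphs with small Lipschitz constant, in any codimension. In particular, it is absolutely continuous on $C^1$ manifolds, and this is false for every $s<d-1$. For $d=1$ and $s=0$, these results settle the $C^1$, Lipschitz, and rectifiable cases left open by the theorem of D\k{a}browski and Orponen on $C^{1,\alpha}$ curves.
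\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Is the equilibrium measure of a curve in space absolutely continuous with respect to length? In the plane this is a question about harmonic functions. In higher dimensions, logarithmic potentials are not harmonic and do not obey the maximum principle, and much less is known. We first collect the facts needed below, and then describe the earlier work and our answer.

\subsection{Potentials and equilibrium measures}
For $0\le s<n$, put $\kappa(r):=r^{-s}/s$ if $s>0$ and $\kappa(r):=-\log r$ if $s=0$, so that $\kappa'(r)=-r^{-s-1}$. All measures are positive and compactly supported. We write $S(\mu)$ for the support of $\mu$, and
\[\kappa\mu(x):=\int\kappa(|x-y|)\,d\mu(y),\qquad I(\mu):=\int\kappa\mu\,d\mu.\]
A property holds \emph{n.e.}\ if it holds outside a set that is null for every measure of finite energy $I$.

Let $A\subset\R^n$ be a compact set carrying a probability measure of finite energy, and let $Q\in C(A)$. The functional $I(\mu)+2\int Q\,d\mu$ has a unique minimizer $\gamma_A^Q$ among the probability measures on $A$. Among those of finite energy, it is characterized by the existence of a constant $c$ with
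\begin{equation}\label{frost}
\kappa\mu+Q\ge c\ \text{ n.e.\ on }A,\qquad \kappa\mu+Q\le c\ \text{ on }S(\mu);
\end{equation}
see \cite{L,BHS}. By uniqueness, $\gamma_A^{Q_j}\to\gamma_A^Q$ vaguely if $Q_j\to Q$ uniformly. The \emph{equilibrium measure} of $A$ is $\gamma_A:=\gamma_A^0$.

We shall use two further facts.

\smallskip
(U) If $\mu(B(x,r))\le Cr^D$ for all $x$ and $r$, where $D>s+1$, then $\kappa\mu\in C^1$. For measures on a fixed compact set that satisfy this bound uniformly, vague convergence implies locally uniform convergence of the potentials and their gradients. Indeed, $\kappa$ and $\kappa'$ are then uniformly integrable.

(P) A compact connected Ahlfors $m$-regular probability space can, for all large $N$, be split into $N$ cells of measure $1/N$ and diameter at most $CN^{-1/m}$, each containing a ball of radius $cN^{-1/m}$ \cite{GL}. The centres of these balls, which we call the centres of the cells, are $cN^{-1/m}$-separated.

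\subsection{Kelvin transformation and harmonic measure}
Fix $y\notin A$. Let $x\mapsto x^*$ be the inversion in the unit sphere about $y$, and let $A_y^*$ be the image of $A$. Then
\begin{equation}\label{inv}
|x^*-z^*|=\frac{|x-z|}{|x-y|\,|z-y|}.
\end{equation}
The Kelvin transform of $\mu$ is given by $d\mu^*(x^*)=|x-y|^{-s}\,d\mu(x)$. Define the \emph{harmonic measure} $\varepsilon_y^A$ as the minimizer of $I(\mu)-2\kappa\mu(y)$ over all measures on $A$ (over probability measures if $s=0$). By \eqref{inv}, this functional equals $I(\mu^*)-2\mu^*(\R^n)/s$ if $s>0$, and $I(\mu^*)$ if $s=0$. Hence, with a positive constant,
\begin{equation}\label{har}
\varepsilon_y^A=\mathrm{const}\cdot(\gamma_{A_y^*})^*.
\end{equation}
For $s\ge n-2$ and arbitrary sets, this relation is the basis of Zorii's study \cite{Z}. It says that the Kelvin transformation exchanges an external field for a change of geometry.

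We use \eqref{har} to carry our results over to harmonic measure. Note also that a measure on a sphere is its own Kelvin transform. This determines the normal derivative of its potential, however sparse the measure may be (Section~\ref{sec-sphere}). Small pieces of such a measure therefore behave as if they lay in a strong external field, and our counterexamples start from there.

\subsection{The problem and the results}
Let $A$ be $d$-dimensional, and let $s=d-1$. If $n=d+1$, then $\gamma_A$ is the classical harmonic measure with pole at infinity. It is absolutely continuous with respect to the Hausdorff measure $\mathcal H^d$ on rectifiable plane arcs, by the theorem of F.~and M.~Riesz (see \cite{GM}), and on Lipschitz graphs, by Dahlberg's theorem \cite{Dah}. On every nondegenerate plane continuum it has dimension $1$, by Makarov's theorem \cite{Mak}.

For $n\ge d+2$, the best result known to us is due to D\k{a}browski and Orponen \cite{DO}: the logarithmic equilibrium measure is absolutely continuous on curves of class $C^{1,\alpha}$, $\alpha>0$. This was new even for $C^\infty$ curves. It leaves open the classes natural to the planar theory, namely $C^1$ curves, Lipschitz graphs, and rectifiable arcs, as well as surfaces and other exponents $s$.

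We prove that for $d-1\le s<d$ and any $n$, the measure $\gamma_A$ has a locally $L^p$ density wherever $A$ is a graph with small Lipschitz constant (Theorem~\ref{th-ac}). Thus $\gamma_A$ and all the $\varepsilon_y^A$ are absolutely continuous on $C^1$ manifolds (Corollary~\ref{cor-ac}). This range of $s$ is sharp (Theorem~\ref{th-sub}).

Our main result is that for $s=d-1$, the smallness of the Lipschitz constant cannot be dropped. For every $d\ge1$, there is a $d$-dimensional Lipschitz graph $A\subset\R^{2d+2}$ with $\dim_HS(\gamma_A)<d$ (Theorem~\ref{th-graph}). There is also a rectifiable Jordan arc in $\R^3$ with $\dim_HS(\gamma_A)<1$ (Theorem~\ref{th-arc}). So none of the three classical theorems above extends to higher codimension.

\begin{remark}
The idea of displacing the pieces of a Cantor set until a prescribed measure becomes its equilibrium measure is due to David, Jeznach, and Julia \cite{DJJ}, who worked in the plane. Iterating a second-order gain in the size of a gradient goes back to Wolff \cite{W}. Lemma~\ref{l-flat} is an inequality of Lewy--Stampacchia type \cite{LS}. Analogues of Dahlberg's theorem for other measures are known for degenerate elliptic operators in higher codimension \cite{DFM} and for the fractional Laplacian in Lipschitz domains \cite{CFR}.
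\end{remark}

\begin{remark}
We do not determine the least codimension in which a graph as in Theorem~\ref{th-graph} exists. In particular, our arc in $\R^3$ is not claimed to be a graph. Nor do we treat large Lipschitz constants when $d-1<s<d$.
\end{remark}

\section{On the absolute continuity of $\gamma_A$}

\begin{theorem}\label{th-ac}
Let $1\le d<n$, $d-1\le s<d$, and $1<p<\infty$. There is $\delta=\delta(n,d,s,p)>0$ with the following property. Suppose that in an open set $O$, the compact set $A$ coincides with the graph of a $\delta$-Lipschitz map $g:\R^d\to\R^{n-d}$. Then $\gamma_A|_O$ is absolutely continuous with respect to $\mathcal H^d|_{A\cap O}$, with density in $L^p_{\rm loc}$.
\end{theorem}

\begin{corollary}\label{cor-ac}
If $d-1\le s<d$ and $A$ is a compact $d$-dimensional $C^1$ submanifold of $\R^n$, possibly with boundary, then $\gamma_A$ and $\varepsilon_y^A$, $y\notin A$, are absolutely continuous with respect to $\mathcal H^d|_A$.
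\end{corollary}

\begin{proof}
Theorem~\ref{th-ac} applies near every interior point. The boundary has finite $\mathcal H^{d-1}$ measure, so it is null for measures of finite energy. Since $A_y^*$ is again a $C^1$ manifold, the assertion on $\varepsilon_y^A$ follows from \eqref{har}.
\end{proof}

\subsection{Auxiliary results}
Put $\beta:=d-s\in(0,1]$. We may assume $\beta p>d$. The Bessel potential space $H:=H^{\beta,p}(\R^d)$ then embeds in a space of bounded H\"older functions, and it contains $W^{1,p}$.

Let $J:=\overline B(0,3)\subset\R^d$. Fix nonnegative $\theta,\zeta\in C_0^\infty(B(0,4))$ such that $\theta=1$ on $J$, $\zeta=0$ on $\overline B(0,1)$, and $\zeta=1$ on $J\setminus B(0,2)$. Constants in this subsection depend only on $n,d,s,p$.

\begin{lemma}\label{l-flat}
There are $C_1,C_2$ such that, if $B\ge1$ and $\|Q\|_H\le B$, then $\gamma_J^{Q+C_1B\zeta}$ has a density of $L^p$ norm at most $C_2B$.
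\end{lemma}

\begin{proof}
By the continuous dependence on the field, we may assume $Q\in C_0^\infty$. Write $W:=Q+C_1B\zeta$ and $\mu:=\gamma_J^W$, and let $c$ be as in \eqref{frost}. Averaging the first inequality in \eqref{frost} over $B(0,1)$ gives $c\le CB$. The second then gives $C_1B\zeta\le C'B$ on $S(\mu)$, with $C'$ independent of $C_1$. Taking $C_1>C'$, we obtain $S(\mu)\subset B(0,2)$.

For $y>0$, let $P_y$ be the probability density on $\R^d$ proportional to $y^\beta(|t|^2+y^2)^{-(d+\beta)/2}$. It is known \cite{CS} that
\[P_y*\kappa(|\cdot|)(t)=\kappa\bigl(\sqrt{|t|^2+y^2}\bigr),\qquad
\lim_{y\to0}\frac{W-P_y*W}{y^\beta}=c_{d,\beta}(-\Delta)^{\beta/2}W.\]
(For $s=0$, this concerns the Poisson kernel of the half-plane.)

The function $u:=\kappa\mu+W-c$ is nonnegative a.e.\ on $J$, and $u(t)\ge-CB\log(2+|t|)$ everywhere. At any $t\in S(\mu)$ we have $u(t)\le0$, and therefore $P_y*u(t)-u(t)\ge-CBy^\beta$. Consequently,
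\[C^{-1}y^{-s}\mu(B(t,y))\le(\kappa\mu-P_y*\kappa\mu)(t)\le(P_y*W-W)(t)+CBy^\beta.\]
Divide by $y^\beta$ and let $y\to0$. At every point of $S(\mu)$, the upper $d$-density of $\mu$ is at most the bounded function $C|(-\Delta)^{\beta/2}W|+CB$. So $\mu$ has a density with a bound of the same form, and its norm in $L^p(J)$ is at most $C_2B$.
\end{proof}

Write $\Gamma(t):=(t,g(t))$, and for $f\in L^p(J)$ put
\[Kf(t):=\theta(t)\int_J\bigl[\kappa(|\Gamma(t)-\Gamma(t')|)-\kappa(|t-t'|)\bigr]f(t')\,dt'.\]

\begin{lemma}\label{l-pert}
If $\delta$ is small enough, then $\|Kf\|_H\le C_3\delta^2\|f\|_p$.
\end{lemma}

\begin{proof}
We use the theorem of Christ and Journ\'e \cite{CJ} (see also \cite{SSS}). Suppose that $|k_0(t)|\le|t|^{-d}$, that $|\nabla k_0(t)|\le|t|^{-d-1}$, and that the integrals of $k_0$ over annuli centred at $0$ are bounded by $1$. Then the operator with kernel
\begin{equation}\label{cj}
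k_0(t-t')\prod_{j=1}^m\int_0^1b_j\bigl(\xi t+(1-\xi)t'\bigr)\,d\xi
\end{equation}
has norm at most $C(1+m)^3\prod\|b_j\|_\infty$ on $L^p(\R^d)$.

The bracket in the definition of $K$ equals $|t-t'|^{\beta-d}\Psi(D^2)$, where
\[D:=\frac{|g(t)-g(t')|}{|t-t'|},\qquad\Psi(u):=\kappa(\sqrt{1+u})-\kappa(1).\]
The function $\Psi$ is analytic for $|u|<1$, and $\Psi(0)=0$. Moreover, $D^{2m}$ is a sum of at most $C^m$ terms. Each is a monomial of degree $2m$ in $(t-t')/|t-t'|$, multiplied by $2m$ averages as in \eqref{cj} of first derivatives of $g$.

Let $\phi$ be a smooth radial cutoff that equals $1$ for $2\epsilon\le|t|\le7$, vanishes unless $\epsilon\le|t|\le8$, and satisfies $|\nabla^j\phi|\le C|t|^{-j}$ for $j\le2$. For $0\le\operatorname{Re}z\le1$, let $K_z$ be the operator with kernel
\[\phi(t-t')\,|t-t'|^{z-d}\,\Psi(D^2).\]
Expand $\Psi$ in its power series.

If $\operatorname{Re}z=0$, the terms of $zK_z$ have the form \eqref{cj}. The cancellation condition holds because $z\int\phi(r)r^{z-1}\,dr$ is uniformly bounded over all intervals.

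If $\operatorname{Re}z=1$, then $K_z$ is bounded on $L^p$ by Young's inequality. Differentiating $\phi(t-t')|t-t'|^{z-d-2m}|g(t)-g(t')|^{2m}$ in $t$ gives kernels \eqref{cj} with $k_0$ odd. Each contains either $2m$ averages, or $2m-1$ averages and a factor that is a first derivative of $g$ at $t$.

In both cases the constants of $k_0$ grow polynomially in $m$ and $|z|$. Summing over $m\ge1$, we obtain for small $\delta$ and real $\tau$
\[\|\tau K_{i\tau}\|_{L^p\to L^p}+\|K_{1+i\tau}\|_{L^p\to W^{1,p}}\le C(1+|\tau|)^C\delta^2,\]
uniformly in $\epsilon$. Complex interpolation of the family $ze^{z^2}K_z$ gives $\|K_\beta\|_{L^p\to H}\le C\delta^2$. Multiply by $\theta$ and let $\epsilon\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{th-ac}}
Let $\gamma:=\gamma_A$, and let $V$ be its constant in \eqref{frost}. If $\bar x$ is a point of $S(\gamma)$ nearest to $x$, then $|\bar x-y|\le2|x-y|$ for all $y\in S(\gamma)$. Hence $\kappa\gamma$ is bounded above on $\R^n$.

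Take a nonnegative $\chi\in C_0^\infty(O)$ with $\int\chi\,d\gamma=1$. It suffices to show that $\chi\gamma$ has an $L^p$ density. After a dilation, the support of $\chi$ projects into $B(0,1)\subset\R^d$. Put
\[\psi(x):=\int(\chi(x)-\chi(y))\,\kappa(|x-y|)\,d\gamma(y)-V\chi(x).\]
For $x,x'$ in a bounded set, the values of the integrand at $x$ and $x'$ differ by at most
\[C|x-x'|\bigl(1+|\kappa(|x-y|)|+|\kappa(|x'-y|)|\bigr).\]
This follows from the mean value theorem if $|x-y|\ge2|x-x'|$, and by estimating the two values separately otherwise. So $\psi$ is locally Lipschitz, and $Q_0:=\theta\cdot(\psi\circ\Gamma)\in H$. Set $B:=2\|Q_0\|_H+1$.

By construction,
\[\kappa(\chi\gamma)+\psi=\chi\cdot(\kappa\gamma-V).\]
The right-hand side is nonnegative n.e.\ on $\Gamma(J)$ and nonpositive on $S(\chi\gamma)$. Regard $\zeta$ as a function on $\Gamma(J)$; it vanishes on $S(\chi\gamma)$. Thus \eqref{frost} shows that
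\begin{equation}\label{loc}
\chi\gamma=\gamma_{\Gamma(J)}^{\psi+C_1B\zeta}.
\end{equation}

Choose $\delta$ so that $C_2C_3\delta^2\le1/2$. Let $\mathcal C$ be the weakly compact convex set of probability densities $f$ on $J$ with $\|f\|_p\le C_2B$. For $f\in\mathcal C$ we have $\|Q_0+Kf\|_H\le B$. By Lemma~\ref{l-flat},
\[f\mapsto\gamma_J^{Q_0+Kf+C_1B\zeta}\]
maps $\mathcal C$ into itself. This map is weakly continuous, since $K:L^p(J)\to C(J)$ is compact. By the Schauder--Tychonoff theorem it has a fixed point $f$.

The bi-Lipschitz map $\Gamma$ preserves finiteness of energy. Hence the conditions \eqref{frost} for $f$ say that the image of $f\,dt$ under $\Gamma$ is the right-hand side of \eqref{loc}. This image is therefore $\chi\gamma$.\qed

\section{Measures close to a sphere}\label{sec-sphere}

Let $\Sigma$ be the unit sphere of $\R^{m+1}$, let $\sigma$ be its normalized surface measure, and assume $s<m-1$. The inversion in $\Sigma$ fixes each $\omega'\in\Sigma$, so \eqref{inv} gives $|x^*-\omega'|=|x-\omega'|/|x|$. Differentiating along a radius yields
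\begin{equation}\label{normal}
\frac{d}{dr}\Big|_{r=1}\kappa(|r\omega-\omega'|)=-\tfrac12|\omega-\omega'|^{-s},\qquad\omega\in\Sigma\setminus\{\omega'\}.
\end{equation}
Every mass on $\Sigma$ thus creates a normal field of the same sign.

Write $\kappa\sigma(x)=v(|x|)$. The function $v$ is $C^1$ by (U). It is nonincreasing, because the kernel is superharmonic in $\R^{m+1}$. By \eqref{normal},
\[\vartheta:=-v'(1)=\frac12\int|\omega-\omega'|^{-s}\,d\sigma(\omega')>0.\]

For a Borel function $a:\Sigma\to[-\eta,\eta]$ and a measure $\nu$ on $\Sigma$, let $\nu^a$ be the image of $\nu$ under $\omega\mapsto(1-a(\omega))\omega$. By (U), $\kappa\sigma^a\to\kappa\sigma$ in $C^1_{\rm loc}$ as $\eta\to0$, uniformly in $a$. Put
\[c(a):=v(1)+2^{-s-1}\int a\,d\sigma.\]

\begin{lemma}\label{l-sphere}
If $\eta$ is small enough, then for all such $a$ and all $\omega\in\Sigma$,
\[\pm\bigl[\kappa\sigma^a((1\mp\eta)\omega)-c(a)\bigr]\ge2^{-s-2}\eta.\]
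\end{lemma}

\begin{proof}
Let $\rho:=|\omega-\omega'|$ and $|b|,|b'|\le\eta$. The distance between $(1-b)\omega$ and $(1-b')\omega'$ is at least $\rho/2$. By \eqref{normal} and Taylor's formula, $\kappa$ of this distance equals
\[\kappa(\rho)+\tfrac12(b+b')\rho^{-s}+O\bigl(\eta\rho^{-s-1}\min\{1,\eta/\rho\}\bigr).\]
As $\rho^{-s-1}$ is $\sigma$-integrable, we obtain
\[\kappa\sigma^a((1-b)\omega)-c(a)=\vartheta b+\int\bigl(\tfrac12\rho^{-s}-2^{-s-1}\bigr)a(\omega')\,d\sigma(\omega')+o(\eta).\]
The weight in the integral is nonnegative, so the integral has modulus at most $(\vartheta-2^{-s-1})\eta$. Take $b=\pm\eta$.
\end{proof}

As a first application, the range of $s$ in Corollary~\ref{cor-ac} is sharp.

\begin{theorem}\label{th-sub}
If $0\le s<d-1$ and $s+1<D<d$, there is a closed $C^1$ hypersurface $A\subset\R^{d+1}$ with $\dim_HS(\gamma_A)=D$.
\end{theorem}

\begin{proof}
Take $m=d$ and split $\Sigma$ as in (P). In each cell place a copy of a fixed Ahlfors $D$-regular Cantor measure, rescaled to mass $1/N$ and to diameter comparable to $N^{-1/d}$, with uniformly bounded distortion. The resulting measures $\nu_N$ tend vaguely to $\sigma$, and $\nu_N(B(x,r))\le Cr^D$ uniformly in $N$.

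Let $\mathcal A$ be the compact convex set of $1$-Lipschitz functions $a:\Sigma\to[-\eta,\eta]$. By (U), $\kappa\nu_N^a\to\kappa\sigma^a$ in $C^1_{\rm loc}$, uniformly in $a\in\mathcal A$. Fix $\eta$ small and then $N$ large. On the shell $\bigl||x|-1\bigr|\le\eta$, the gradient of $\kappa\nu_N^a$ is then as close as we wish to $-\vartheta x/|x|$.

By Lemma~\ref{l-sphere} and the implicit function theorem, the part of $\{\kappa\nu_N^a=c(a)\}$ in this shell is $\{(1-\tilde a(\omega))\omega:\omega\in\Sigma\}$, for a $C^1$ function $\tilde a\in\mathcal A$ that depends continuously on $a$. Schauder's theorem gives $a$ with $\tilde a=a$. The corresponding surface $A$ carries $\nu_N^a$, whose potential is constant on $A$. Thus $\gamma_A=\nu_N^a$.
\end{proof}

\section{A Lipschitz graph with singular equilibrium measure}

Throughout this section $s=d-1$, so that $\kappa'(r)=-r^{-d}$.

\begin{theorem}\label{th-graph}
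For every $d\ge1$, there is a Lipschitz map from a closed cube in $\R^d$ to $\R^{d+2}$ whose graph $A\subset\R^{2d+2}$ satisfies $\dim_HS(\gamma_A)<d$.
\end{theorem}

\begin{theorem}\label{th-arc}
There is a rectifiable Jordan arc $A\subset\R^3$ whose logarithmic equilibrium measure satisfies $\dim_HS(\gamma_A)<1$.
\end{theorem}

By \eqref{har}, for $y\notin A$ the harmonic measure of the rectifiable arc $A_y^*$ with pole $y$ is then singular as well.

The plan is as follows. A small mass in a strong field is spread over a thin ring, nearly perpendicular to the field, on which the total potential is constant. The field turns out to become stronger at \emph{every} point of the ring. The step can therefore be repeated with a slightly larger $d$-dimensional density, which leads to a Cantor set of dimension less than $d$. On one side of this set the potential exceeds its equilibrium value, so the pieces can be joined there without attracting any charge.

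\subsection{Amplification of the field}
Let $\sigma_\rho$ be the normalized surface measure on the sphere $\{|p|=\rho\}$ in $\R^{d+1}$. For $0<\tau\le1/2$, put
\[S:=\{p\in\R^{d+1}:1\le|p|\le1+\tau\},\qquad\nu:=\int_0^1\sigma_{1+\tau u}\,du.\]
Let $U:=\kappa\nu$ on $\R^{d+1}$, and define
\[\mathcal G(p):=|\nabla U(p)|^2+2\int\frac{U(p)-U(p')}{|p-p'|^{d+1}}\,d\nu(p').\]

\begin{lemma}\label{l-ring}
If $\tau$ is small enough, then $0.24\le\mathcal G\le0.38$ on $S$.
\end{lemma}

\begin{proof}
The kernel is harmonic in $\R^{d+1}\setminus\{0\}$. Let $|p|=1+\tau u$ and $|p'|=1+\tau u'$. By Newton's theorem, $\nabla U(p)=-u\,p/|p|^{d+1}$, whence
\[U(p)-U(p')=\tfrac12\tau(u'^2-u^2)(1+O(\tau)).\]
Poisson's formula gives, for $\rho\ne|p|$,
\[\int\frac{d\sigma_\rho(p')}{|p-p'|^{d+1}}=\frac{\max\{\rho,|p|\}^{1-d}}{\bigl|\rho^2-|p|^2\bigr|}.\]
Therefore, uniformly in $u\in[0,1]$,
\begin{align*}
\mathcal G(p)&=u^2+\frac12\int_0^1(u+u')\operatorname{sgn}(u'-u)\,du'+O(\tau)\\
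&=\frac14+\frac{u(1-u)}2+O(\tau).
\end{align*}
The main term lies in $[1/4,3/8]$.
\end{proof}

Fix such a $\tau$. Let $\e$ be the last basis vector of $\R^{d+2}=\R^{d+1}\times\R$. For a Borel function $h:S\to[-1,1]$, let $\nu_h$ be the image of $\nu$ under $p\mapsto(p,h(p))$. Since $\nu$ has a bounded density in $\R^{d+1}$, fact (U) applies to these measures. Moreover, there is $C_0=C_0(d)$ such that
\begin{equation}\label{c0}
|\kappa\nu_h|+|\nabla\kappa\nu_h|\le C_0\quad\text{on }B(0,3)\subset\R^{d+2}.
\end{equation}

\begin{lemma}\label{l-amp}
For every sufficiently large $L$ there is $\epsilon>0$ with the following property. If $L\le E\le2L$ and
\[|Eh(p)+\kappa\nu_h(p,h(p))|\le\epsilon\quad\text{for all }p\in S,\]
then
\[0.21<|E\e+\nabla\kappa\nu_h(p,h(p))|^2-E^2<0.39\quad\text{for all }p\in S.\]
\end{lemma}

\begin{proof}
For $L\ge2C_0$, the hypothesis and \eqref{c0} give
\begin{equation}\label{lip}
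E|h(p)-h(p')|\le2C_0|p-p'|+4\epsilon.
\end{equation}
So $h$ is within $4\epsilon/E$ of a $(2C_0/E)$-Lipschitz function. By the Arzel\`a--Ascoli theorem and (U), it is enough to treat $\epsilon=0$.

Put $U_h(p):=\kappa\nu_h(p,h(p))=-Eh(p)$. By \eqref{lip}, the distance between $(p,h(p))$ and $(p',h(p'))$ is $|p-p'|(1+O(E^{-2}))$. Hence $U_h=U+O(E^{-2})$, and the component of $\nabla\kappa\nu_h(p,h(p))$ orthogonal to $\e$ is $\nabla U(p)+O(E^{-2})$. The component $Z$ along $\e$ satisfies
\[EZ=\int\frac{U_h(p)-U_h(p')}{|p-p'|^{d+1}}\,d\nu(p')+O(E^{-2}).\]
The function $U_h-U$ is $3C_0$-Lipschitz and of size $O(E^{-2})$. Replacing $U_h$ by $U$ therefore changes the integral by $O(E^{-2}\log E)$. In particular $Z=O(E^{-1})$, and
\[|E\e+\nabla\kappa\nu_h(p,h(p))|^2-E^2=\mathcal G(p)+O(E^{-2}\log E).\]
Now apply Lemma~\ref{l-ring}.
\end{proof}

\subsection{A family of Cantor sets}
We use Section~\ref{sec-sphere} with $m=d+1$. We choose first $L$ large, and then $N=M^d$ with $M$ a large integer. The symbol $o(\cdot)$ refers to $N\to\infty$ with $L$ fixed, and is uniform in all other data. Put
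\begin{gather*}
\lambda:=\Bigl(1+\frac1{5L^2}\Bigr)^{1/2},\quad q:=(N\lambda)^{-1/d},\quad\ell:=N^{-1/(d+1)},\quad\eta:=\frac1{\log N},\\
m_k:=N^{-k},\qquad r_k:=r_0q^k,\qquad\Theta_k:=m_kr_k^{-d}=r_0^{-d}\lambda^k.
\end{gather*}
Here $r_0$, which does not depend on $N$, is fixed by $\Theta_1=5\vartheta/(6L)$. Note that $q=o(\ell)$. Let $\delta$ be either $1/N$ or $0$.

Split $(S,\nu)$ and $(\Sigma,\sigma)$ into $N$ cells as in (P), with centres $p_i$ and $\omega_i$ respectively. Both spaces have dimension $d+1$, so separation of the centres gives
\begin{equation}\label{sum}
\frac1N\sum_{l\ne i}|p_l-p_i|^{-d-1}\le C\log N,
\end{equation}
and likewise for the $\omega_i$.

Below, $w$ is a word of length $k$ in the letters $1,\dots,N$. Let $I_\varnothing\subset\R^d$ be the closed cube of side $r_0$ centred at $0$. Given a cube $I_w$ of side $r_k$, divide it into $N$ congruent closed cubes $I'_{wi}$. Let $I_{wi}$ be the cube concentric with $I'_{wi}$ of side $r_{k+1}=\lambda^{-1/d}r_k/M$. Denote the centre of $I_w$ by $t_w$.

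To each nonempty word we attach two parameters,
\[h_w\in[-\tfrac1{10},\tfrac1{10}],\qquad b_w\in\overline B(0,\tfrac1{10})\subset\R^{d+1}.\]
Let $\mathcal P$ be the product of all these sets. It is convex, and compact in the product topology.

Choose rotations $T(b)$ of $\R^{d+2}$, continuous in $b$, with $T(b)\e=(b,1)/|(b,1)|$. Choose also rotations $O_i$ with $O_i\e=-\omega_i$. Define points and rotations recursively by
\begin{align*}
x_i&:=(1-10\eta h_i)\omega_i,&R_i&:=O_iT(b_i),\\
x_{wi}&:=x_w+r_kR_w(p_i,h_{wi}),&R_{wi}&:=R_wT(b_{wi})\qquad(k\ge1).
\end{align*}
We work in $\R^{d+2}\times\R^d$, with partial gradients $\nabla_x$ and $\nabla_t$, and put
\[X_w:=(x_w,\delta t_w),\qquad\Phi_w(y,t):=X_w+r_k(R_wy,t).\]

Along every infinite word the points $X_w$ converge. Let $F$ be the set of all limits, and $F_w$ the set of limits along words that begin with $w$. For large $N$,
\begin{equation}\label{box}
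F_w\subset\Phi_w\bigl(\{(y,t):|(y,t)|\le2,\ |y\cdot\e|\le\tfrac15\}\bigr).
\end{equation}
Since $q=o(\ell)$, for $i\ne l$ we also have
\begin{equation}\label{sep}
\operatorname{dist}\bigl(B(X_{wi},20r_{k+1}),F_{wl}\bigr)\ge\tfrac12r_k|p_i-p_l|.
\end{equation}
For $k=0$, the right-hand side is to be replaced by $\frac12|\omega_i-\omega_l|$.

Let $\mu$ be the probability measure on $F$ with $\mu(F_w)=m_k$. By \eqref{box},
\begin{equation}\label{dim}
\dim_HF\le\frac{\log N}{\log(1/q)}=\frac{d\log N}{\log N+\log\lambda}<d.
\end{equation}

Let $u_w$ be the potential of $\mu|_{F\setminus F_w}$. Let $a$ be the function on $\Sigma$ that equals $10\eta h_i$ on the $i$th cell. The kernel scales as $\kappa(r\rho)=r^{1-d}\kappa(\rho)+\kappa_0(r)$, where $\kappa_0(r):=-\log r$ if $d=1$ and $\kappa_0:=0$ otherwise. Accordingly, put
\[c_1:=c(a),\qquad c_{k+1}:=c_k+(m_k-m_{k+1})\kappa_0(r_k),\qquad V:=\lim_{k\to\infty}c_k.\]
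Summation by parts gives
\begin{equation}\label{V}
V=c_k+m_k\kappa_0(r_k)+o(\Theta_kr_k),\qquad V=v(1)+o(1).
\end{equation}

\begin{lemma}\label{l-est}
The following hold for all parameters in $\mathcal P$ and all $k\ge1$.
\begin{itemize}
\item[(a)] $|D^2u_w|=o(\Theta_k/r_k)$ on $B(X_w,10r_k)$, and $\nabla_tu_w(X_w)=o(\Theta_k)$.
\item[(b)] Let $h$ equal $h_{wl}$ on the $l$th cell of $S$. If $(y,t)$ lies within $O(q)$ of the segment $\{((p_i,z),0):|z|\le2\}$, then
\[\frac{(u_{wi}-u_w)(\Phi_w(y,t))-(c_{k+1}-c_k)}{\Theta_kr_k}=\kappa\nu_h(y)+O(\ell\log N).\]
The same estimate holds for the gradients in $y$.
\item[(c)] If $(x,t)$ lies within $O(r_1)$ of $\{(\rho\omega_i,0):\frac12\le\rho\le2\}$, then $u_i(x,t)=\kappa\sigma^a(x)+O(\ell\log N)$. The same estimate holds for the gradients in $x$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $0\le j<k$, consider the points of $F$ whose words have exactly $j$ initial letters in common with $w$. By \eqref{sep} and \eqref{sum}, they contribute at most $C_L\Theta_jr_j^{-1}\log N$ to $|D^2u_w|$. Their $t$-coordinates differ from that of $X_w$ by at most $\sqrt d\,\delta r_j$, so they contribute at most $C_L\delta\Theta_j\log N$ to $|\nabla_tu_w(X_w)|$. Summing over $j$ gives the bounds
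\[C_L\,q\log N\cdot\Theta_k/r_k\qquad\text{and}\qquad C_L\,\delta\log N\cdot\Theta_k/(\lambda-1).\]
Since $\lambda$ does not depend on $N$, this proves (a).

(b) The left-hand side is the potential of the image of $m_k^{-1}\mu|_{F_w\setminus F_{wi}}$ under $\Phi_w^{-1}$. Compare the part coming from $F_{wl}$ with the part of $\nu_h$ lying over the $l$th cell. Both have mass $1/N$ and lie within $O(\ell)$ of $((p_l,h_{wl}),0)$.

If $|p_l-p_i|\ge C\ell$, their potentials and gradients at $(y,t)$ and $(y,0)$, respectively, differ by $O(N^{-1}\ell|p_l-p_i|^{-d-1})$. These errors are summed by \eqref{sum}. The boundedly many remaining parts contribute $O(\ell)$, by the separation of the $p_l$ and the boundedness of the density of $\nu$.

The proof of (c) is the same.
\end{proof}

\subsection{Choice of the parameters}

\begin{lemma}\label{l-fix}
There is a point of $\mathcal P$ such that, for every nonempty word $w$,
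\begin{equation}\label{ind}
u_w(X_w)=c_k,\qquad\nabla_xu_w(X_w)=E_w\Theta_kR_w\e,\qquad L\le E_w\le\sqrt2L.
\end{equation}
For these parameters, $\kappa\mu=V$ on $F$.
\end{lemma}

\begin{proof}
For every nonempty $w$, write
\[G_w=(G_w',G_w''):=T(b_w)R_w^{-1}\nabla_xu_w(X_w)\in\R^{d+1}\times\R.\]
Thus $G_{wi}=R_w^{-1}\nabla_xu_{wi}(X_{wi})$ and $G_i=O_i^{-1}\nabla_xu_i(X_i)$. Put
\[\varphi_w:=u_w(X_w)-c_k,\qquad\psi_w:=G_w''b_w-G_w'.\]
These functions are continuous on $\mathcal P$. Indeed, the points of $F$ depend continuously on the parameters, uniformly in their words, and $X_w$ stays away from $F\setminus F_w$ by \eqref{sep}.

Map $\mathcal P$ into itself by replacing each $h_w$ and $b_w$ by the admissible values nearest to $h_w-\varphi_w$ and $b_w-\psi_w$. By the Schauder--Tychonoff theorem, this map has a fixed point. There, for every $w$,
\begin{equation}\label{alt}
\begin{aligned}
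&\varphi_w=0,\quad\text{or}\quad|h_w|=\tfrac1{10}\text{ and }h_w\varphi_w<0;\\
&\psi_w=0,\quad\text{or}\quad|b_w|=\tfrac1{10}\text{ and }b_w\cdot\psi_w<0.
\end{aligned}
\end{equation}
If $\varphi_w=0$, $\psi_w=0$, and $G_w''>0$, then the two equalities in \eqref{ind} hold with $E_w=|G_w|/\Theta_k$. We now prove \eqref{ind} by induction on $k$.

Let $k=1$. Since $\ell\log N=o(\eta)$, Lemmas~\ref{l-sphere} and \ref{l-est}(c) give $h_i\varphi_i>0$ whenever $|h_i|=1/10$. Also $G_i=\vartheta\e+o(1)$, so $b_i\cdot\psi_i>0$ whenever $|b_i|=1/10$. By \eqref{alt}, both $\varphi_i$ and $\psi_i$ vanish. Moreover, $E_i=6L/5+o(1)$, which lies in the required range.

Assume \eqref{ind} for $w$. By Lemma~\ref{l-est}(a),
\begin{equation}\label{lin}
u_w(\Phi_w(y,t))=c_k+\Theta_kr_k\bigl(E_w\,y\cdot\e+o(1)\bigr)\quad\text{in }C^1(B(0,10)).
\end{equation}
Combined with Lemma~\ref{l-est}(b), this gives
\begin{align*}
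\varphi_{wi}&=\Theta_kr_k\bigl(E_wh_{wi}+\kappa\nu_h(p_i,h_{wi})+o(1)\bigr),\\
G_{wi}&=\Theta_k\bigl(E_w\e+\nabla\kappa\nu_h(p_i,h_{wi})+o(1)\bigr).
\end{align*}
For $L\ge100(C_0+1)$, estimate \eqref{c0} shows that $G''_{wi}>0$ and excludes both second alternatives in \eqref{alt}. So $\varphi_{wi}=0$ and $\psi_{wi}=0$ for all $i$.

The cells have diameter $o(1)$, and hence $E_wh(p)+\kappa\nu_h(p,h(p))=o(1)$ on all of $S$. For large $N$, Lemma~\ref{l-amp} yields
\[E_w^2+\tfrac15\le\lambda^2E_{wi}^2\le E_w^2+\tfrac25.\]
Since $L^2+\frac15=\lambda^2L^2$, we obtain $L^2\le E_{wi}^2\le2L^2$. The error terms are uniform in $w$, so a single $N$ serves for the whole induction.

Finally, let $X\in F$, and let $w$ run through the initial segments of its word. Then $u_w(X)\to\kappa\mu(X)$ by monotone convergence, the kernel being bounded below on $F\times F$. On the other hand, $u_w(X)\to V$ by \eqref{lin}, because $\Theta_kr_k\to0$.
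\end{proof}

\subsection{Joining the pieces}
Fix the parameters given by Lemma~\ref{l-fix}. Choose $\rho_0=\rho_0(d)\in(0,1/4)$ such that $-v'\ge\vartheta/2$ on $[1-2\rho_0,1+\rho_0]$. Put
\[z_\varnothing:=0,\qquad z_w:=x_w+r_kR_w\e\quad(k\ge1).\]
Let $\Lambda_{wi}\subset\R^{d+2}$ be the path of two segments from $z_{wi}$ to $z_w$ whose middle vertex is $z_{wi}+r_kR_w\e$ if $k\ge1$, and $z_i-\rho_0\omega_i$ if $k=0$.

\begin{lemma}\label{l-path}
We have $\kappa\mu(x,\delta t)>V$ for all $x\in\Lambda_{wi}$ and $t\in I'_{wi}$.
\end{lemma}

\begin{proof}
Let $k\ge1$, and suppose that $|(y,t')|\le3$ and $y\cdot\e\ge1/2$. By \eqref{box}, the distances from $(y,t')$ to the points of $\Phi_w^{-1}(F_w)$ lie between $3/10$ and $5$. So \eqref{lin} and \eqref{V} give, with $C=C(d)$,
\begin{equation}\label{high}
\kappa\mu(\Phi_w(y,t'))-V\ge\Theta_kr_k(L/2-C)>0.
\end{equation}
This proves the assertion on the second segment of $\Lambda_{wi}$. Applied to the word $wi$, it also proves it at the initial point $z_{wi}$, for every $k\ge0$.

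Next we show that the potential increases along the first segment, whose direction is $R_w\e$. By \eqref{lin}, Lemma~\ref{l-est}(b), and \eqref{c0}, the derivative of $u_{wi}$ in this direction is at least $\Theta_k(L-C_0-1)$. Since $R_w\e\cdot R_{wi}\e>0$, inclusion \eqref{box} shows that the segment stays at distance at least $r_{k+1}/2$ from $F_{wi}$. The potential of $\mu|_{F_{wi}}$ therefore has gradient at most $2^d\Theta_{k+1}\le2^{d+1}\Theta_k$ there. For large $L$ the total derivative is positive.

Now let $k=0$. On the first segment, the derivative of $u_i$ in the direction $-\omega_i$ is at least $\vartheta/2-o(1)$, by Lemma~\ref{l-est}(c). As before, $F_i$ contributes at most $2^d\Theta_1$, which is less than $\vartheta/4$ for large $L$. On the second segment $|x|\le1-\rho_0+o(1)$, and $\mu\to\sigma$ vaguely as $N\to\infty$. By the monotonicity of $v$ and by \eqref{V},
\[\kappa\mu(x,\delta t)-V\ge v(1-\rho_0)-v(1)-o(1)>0.\qedhere\]
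\end{proof}

\subsection{Proof of Theorem~\ref{th-graph}}
Let $\mathcal K\subset I_\varnothing$ be the Cantor set determined by the cubes $I_w$. Its complement in $I_\varnothing$ is the union of the collars $I'_{wi}\setminus\operatorname{int}I_{wi}$. Define $g:I_\varnothing\to\R^{d+2}$ on such a collar by letting $g(t)$ run along $\Lambda_{wi}$ at constant speed as $|t-t_{wi}|_\infty$ grows from $r_{k+1}/2$ to $r_k/(2M)$. Then $g=z_{wi}$ on $\partial I_{wi}$ and $g=z_w$ on $\partial I'_{wi}$, so the definitions agree where collars meet.

The path $\Lambda_{wi}$ has length at most $C_Lr_k$, while the collar has width $(1-\lambda^{-1/d})r_k/(2M)$. The Lipschitz constants on the collars are therefore bounded independently of $w$.

Let $g_k$ equal $z_w$ on each cube $I_w$ of generation $k$, and equal $g$ elsewhere. These maps are uniformly Lipschitz and converge uniformly. Thus $g$ extends to a Lipschitz map on $I_\varnothing$, and $t\mapsto(g(t),\delta t)$ maps $\mathcal K$ bijectively onto $F$.

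Take $\delta=1/N$. Then
\[A:=\{(g(t),\delta t):t\in I_\varnothing\}\]
is a Lipschitz graph over the cube $\delta I_\varnothing$. By Lemmas~\ref{l-fix} and \ref{l-path}, $\kappa\mu=V$ on $S(\mu)=F\subset A$ and $\kappa\mu>V$ on $A\setminus F$. In particular $I(\mu)=V<\infty$, and \eqref{frost} gives $\gamma_A=\mu$. The theorem follows from \eqref{dim}.\qed

\subsection{Proof of Theorem~\ref{th-arc}}
Take $d=1$ and $\delta=0$, so that the whole construction lies in $\R^3$. The Lipschitz path $g$ maps $\mathcal K$ bijectively onto $F$. It maps $I_\varnothing\setminus\mathcal K$ into the open set $\Omega:=\{\kappa\mu>V\}$, which is disjoint from $F$. On $I_\varnothing\setminus\mathcal K$ it is piecewise affine, with a locally finite set of nodes.

Enumerate the nodes and move their images one at a time, so that no four of the new vertices are coplanar. Make each displacement smaller than the lengths of the adjacent parameter intervals, and smaller than the distances from the adjacent original segments to $\R^3\setminus\Omega$. Interpolate affinely between the new vertices, and keep $g$ unchanged on $\mathcal K$.

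The new path is Lipschitz and still maps $I_\varnothing\setminus\mathcal K$ into $\Omega$. Two of its segments meet only if they are consecutive, and then only at their common vertex. Hence the path is injective, and its image $A$ is a rectifiable Jordan arc with $F\subset A\subset F\cup\Omega$. Again $\gamma_A=\mu$ by \eqref{frost}, and \eqref{dim} completes the proof.\qed

\end{document}
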